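\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\opt}{\operatorname{OPT}}

\title{Weighted Flow Time on Two Machines without Migration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the offline problem of minimizing the weighted flow time of $n$ jobs on a fixed number of machines, where jobs may be preempted but may not migrate. On one machine there is a polynomial-time approximation scheme (STOC '23). On two or more machines the known schemes take quasi-polynomial time (ORL '05, SODA '24), and it has been open whether polynomial time suffices for any constant ratio.

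We show that it does not, assuming the Exponential Time Hypothesis: already on two identical machines, no polynomial-time algorithm has ratio $n^{o(1)}$. We also give a matching algorithm. For ratios $\rho$ between $\log^2 n$ and a fixed power of $n$, the best running time of a $\rho$-approximation is $n^{\Theta(\log n/\log\rho)}$. In particular, ratio $n^{\epsilon}$ takes time $n^{\Theta(1/\epsilon)}$. The algorithm allows unrelated machines and arbitrarily large input numbers.
\end{abstract}

\section{Introduction}

Machine scheduling asks how a few machines should divide their time among jobs that become available at different moments. A standard measure of the service a job receives is its \emph{flow time}, the time from its release to its completion. When jobs differ in importance, one minimizes the \emph{weighted} sum of flow times. As usual for this objective, a job may be preempted and resumed later.

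For a single machine, the approximability of weighted flow time was a long-standing question~\cite{SW99}, and it is now resolved. Batra, Garg and Kumar~\cite{BGK18} obtained a constant ratio in pseudo-polynomial time, and Feige, Kulkarni and Li~\cite{FKL19} made the time polynomial. The ratio was then lowered to $2+\epsilon$~\cite{RW21} and to $1+\epsilon$~\cite{ARW23}.

Much less is known once a second machine is added. We consider the \emph{non-migratory} model, in which each job is processed entirely on one machine. For a fixed number of machines and suitably bounded input numbers, Bansal~\cite{Ban05} gave an approximation scheme with quasi-polynomial running time. Armbruster, Rohwedder and Wiese~\cite{ARW24} gave a simpler one. They single out two machines, or constantly many, as the next question after the single-machine case, and note that no polynomial-time $O(1)$-approximation is known there.

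\paragraph{Quasi-Polynomial versus Polynomial Time.}
On one machine, a quasi-polynomial scheme~\cite{CK02} was the forerunner of the polynomial one, and the same might be expected on two machines. Moreover, the existing schemes show that on bounded instances a constant ratio cannot be NP-hard, unless NP has quasi-polynomial algorithms. We show that the superpolynomial running time is nevertheless necessary, even for very weak approximations.

\subsection{Our Results}

Let $n$ be the number of jobs and $m$ the number of machines. We write ETH for the Exponential Time Hypothesis. Our results are:
\begin{enumerate}
\item Under ETH, for every fixed $m\ge2$, a $\rho$-approximation on $m$ identical machines requires time $n^{\Omega(\log n/\log(\rho\log n))}$, even when all input numbers are $O(n^2)$ (Theorem~\ref{thm:lower}). So no polynomial-time algorithm has ratio $n^{o(1)}$, and every constant ratio requires time $n^{\Omega(\log n/\log\log n)}$.
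\item For every integer $2\le R\le n$, there is an $O(R\log n)$-approximation on $m$ unrelated machines whose running time is $n^{O(m\log n/\log R)}$ times a polynomial in the input length (Theorem~\ref{thm:upper}). No bound on the input numbers is assumed.
\end{enumerate}
The first result answers the question of~\cite{ARW24} negatively for the non-migratory model. For fixed $m$ and $\rho\ge\log^2n$, taking $R=\Theta(\rho/\log n)$ shows that the two results agree up to a constant factor in the exponent. In particular, polynomial time achieves ratio $n^{\epsilon}$ for every constant $\epsilon>0$, but not ratio $n^{o(1)}$.

\paragraph{Paper Structure.}
Section~\ref{sec:prelim} defines the problem and recalls the single-machine tool that we use. Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:upper} gives the algorithm. The appendices contain the proofs of the supporting statements.

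\subsection{Our Techniques}

One step of our algorithm uses the way in which Azar, Leonardi and Touitou~\cite{ALT21} analyze scheduling with inaccurate processing times, building on~\cite{BD07,AT18}. Pending jobs are kept in stacks, separately for each weight, and a horizontal \emph{bar} is drawn across the stacks. The cost at a given moment is governed by the lowest bar that has no volume above it. On one machine, a greedy rule controls the volume above all bars simultaneously, and they show that rough estimates of the job sizes suffice for this. On two machines these volumes depend on the assignment.

\textbf{The lower bound} uses the pending volumes above $K$ weight levels as $K$ registers. One machine stores jobs of $K+1$ different weights. Later, a long stream of small jobs tests each register against a threshold. Such streams are a familiar device in flow time lower bounds~\cite{KTW99,LR07}.

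The difficulty is to correlate the registers, since jobs of different weights can be assigned independently. We use the other machine for this. A final stream forces that machine to work without idling and to receive an exact total load. Not idling gives only one-sided constraints, but scaling the successive batches of jobs by slightly different factors turns all of them into equations. These equations force groups of jobs of different weights to stay together. Each register holds $\Theta(\log n)$ bits, while adding one multiplies the number of jobs by only about $\rho$. This gives the exponent $\log n/\log\rho$.

\textbf{The algorithm} divides the weights into overlapping layers of polynomial range, in the spirit of~\cite{FKL19}. Within a layer it uses a coarse version of the aligned deadlines of~\cite{BGK18,ARW24}. For polynomially bounded input numbers this known idea would suffice, and our contribution is to remove that bound.

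The schedules of different layers share an assignment but may conflict in time. The bar argument resolves the conflicts, because it allows each moment to be justified by a different layer. To find the common assignment, we shift the release times slightly, so that a dynamic program accesses the layers in last-in-first-out order.

\subsection{Related Work}

When the number of machines is part of the input, unweighted flow time has a logarithmic approximation on identical machines, with migration~\cite{LR07} or without it~\cite{AALR02}. It has a polylogarithmic approximation on unrelated machines~\cite{BK15}. The weighted non-migratory problem is then $n^{\Omega(1)}$-hard to approximate (see~\cite{BK15}), but this does not apply to a fixed number of machines. Bringmann, D\"urr and W\c{e}grzycki~\cite{BDW26} prove tight lower bounds for exact pseudo-polynomial algorithms for several multi-machine problems. There the exponent grows with the number of machines, whereas ours grows on two machines.

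Online, single-machine weighted flow time has competitive ratio logarithmic in the range of the weights, sizes or densities~\cite{BD07,AT18}. These bounds survive a constant distortion of the sizes~\cite{ALT21}. A constant competitive ratio is impossible for deterministic algorithms~\cite{BC09} and for randomized ones~\cite{Lin26}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{The Scheduling Problem.}
There are $m$ machines and $n\ge2$ jobs. Job $q$ has a release time $r_q\ge0$, a weight $w_q>0$, and a size $p_{iq}>0$ on each machine $i$. These are integers given in binary, except that a job may have infinite size on some, but not all, machines. The machines are \emph{identical} if $p_{iq}=p_q$ for all $i$, and \emph{unrelated} in general.

A schedule assigns each job $q$ to one machine $i$ and processes it there for $p_{iq}$ time units after $r_q$, possibly with preemptions. A machine processes one job at a time. If $C_q$ is the completion time of $q$, the \emph{cost} is
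\[
\sum_q w_q(C_q-r_q)=\int_0^\infty W(t)\,\mathrm{d}t,
\]
where $W(t)$ is the weight of the jobs \emph{pending} at $t$, that is, released and not completed.

\paragraph{The Complexity Assumption.}
By the sparsification lemma~\cite{IPZ01}, ETH~\cite{IP01} implies the following. There is a constant $\delta>0$ such that satisfiability of 3-CNF formulas with $v$ variables and $c$ clauses cannot be decided in time $O(2^{\delta(v+2c)})$.

\paragraph{Notation.}
Logarithms without a subscript are in base $2$. We write $w(S)$ for the weight of a set $S$ of jobs. The \emph{volume} of a set of pending jobs is their total remaining processing time. EDF is the rule that processes a pending job of earliest deadline. On one machine, it meets all deadlines whenever some preemptive schedule does~\cite{Horn74}.

\paragraph{Stacks and Bars.}
Consider one machine with at most $n$ jobs, whose weights are powers of $2$. The \emph{stack rule}~\cite{BD07} keeps one stack of pending jobs for each weight, sorted so that a job of least remaining volume is on top. The \emph{height} of a stack is its total weight. The rule processes the top job of a highest stack, breaking ties in a fixed way.

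\begin{defn}[excusing set]
A set $S$ of jobs \emph{excuses} time $t$ if some schedule completes, by time $t$, all jobs outside $S$ that are released by $t$. Let $\Phi(t)$ be the minimum weight of such a set.
\end{defn}

The next lemma is the bar argument of~\cite{BD07,ALT21}, specialized to exact sizes. Appendix~\ref{app:prelim} proves it in the form that we need.

\begin{lem}\label{lem:bar}
Under the stack rule, $W(t)\le(\log n+2)\,\Phi(t)$ at every time $t$.
\end{lem}

\section{Weighted Flow Time -- Lower Bound for Identical Machines}\label{sec:lower}

This section proves the following theorem.

\begin{thm}\label{thm:lower}
Assume ETH. There is a constant $\gamma>0$ such that the following holds for every fixed $m\ge2$. Let $\rho(n)$ be a non-decreasing function with positive integer values, computable in time $O(n)$, with $\rho(n)\le n^\gamma$ for large $n$. Define
\[
\kappa(n):=\frac{\log n}{\log(\rho(n)\log n)}.
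\]
Then no algorithm for $m$ identical machines has, for all large $n$, approximation ratio $\rho(n)$ and running time $O(n^{\gamma\kappa(n)})$. This holds even if all input numbers are $O(n^2)$.
\end{thm}

\subsection{The Construction}

We reduce from a multidimensional knapsack problem.

\begin{defn}[selection instance]
A \emph{selection instance} with parameters $(\nu,K,M)$ consists of vectors $a^{i,z}\in\{0,\dots,M-1\}^K$, for $1\le i\le\nu$ and $z\in\{0,1\}$, and integers $0\le b_1,\dots,b_K<\nu M$. A \emph{solution} is a choice $z_1,\dots,z_\nu\in\{0,1\}$ with $\sum_i a^{i,z_i}_\ell\le b_\ell$ for all $1\le\ell\le K$.
\end{defn}

Fix such an instance. Let $\eta:=7\nu(K+1)+4m$, and fix an integer $g\ge\eta$, which will determine the gap. Set
\[
\theta:=\nu(K+1)^2,\qquad \sigma:=\theta(K+1)M,\qquad \Gamma:=\nu^2\sigma+g.
\]
We use some fractional weights and times, and scale them to integers at the end.

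\paragraph{Items.}
Put $a^{i,z}_0=a^{i,z}_{K+1}=0$. There is one \emph{item} $(i,z,\ell)$ for each \emph{row} $1\le i\le\nu$, each $z\in\{0,1\}$, and each \emph{level} $1\le\ell\le K+1$. Its \emph{tag} is $(K+1)^z$ if $\ell\le K$, and $-K(K+1)^z$ if $\ell=K+1$. Its \emph{code} is
\[
\theta\,\bigl(M+a^{i,z}_\ell-a^{i,z}_{\ell-1}\bigr)+\text{tag}.
\]
Codes are positive, since $\theta>K(K+1)$. The $K+1$ items with the same $i$ and $z$ form the \emph{bundle} $(i,z)$. The tags of a bundle sum to $0$, and its codes sum to $\sigma$.

\paragraph{Times.}
Let $t_i:=\sigma\sum_{h=1}^{i-1}(\Gamma+h)$ for $1\le i\le\nu+1$, and let $T_0:=t_{\nu+1}$. Define the thresholds
\[
c_\ell:=\Gamma\theta\,(\nu\ell M+b_\ell+1)-g\quad(1\le\ell\le K),\qquad c_{K+1}:=T_0.
\]
Since $0\le b_\ell<\nu M$, we have $0<c_1<\dots<c_K<\nu\Gamma\sigma\le T_0$. For $1\le\ell\le K+1$, let
\[
L_\ell:=T_0\,g^\ell,\qquad \tau_\ell:=2T_0+c_\ell+\sum_{h=1}^{\ell-1}L_h,
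\]
and let $T:=\tau_{K+1}$. The intervals $[\tau_\ell,\tau_\ell+L_\ell)$ are disjoint and appear in order of $\ell$. As $g\ge2$,
\begin{equation}\label{eq:tau}
\tau_\ell\le 3T_0+\sum_{h=1}^{\ell-1}T_0g^h\le 3T_0\,g^{\ell-1}.
\end{equation}

\paragraph{Jobs.}
The scheduling instance consists of the following jobs.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llll}
\hline
Jobs & Release times & Size & Weight\\
\hline
item $(i,z,\ell)$ & $t_i$ & $(\Gamma+i)\cdot\text{code}$ & $g^{-\ell}$\\
one \emph{filler} & $0$ & $2T_0$ & $g^{-1}$\\
one \emph{plug} & $T_0$ & $T-T_0$ & $g^{-K-1}$\\
$m-2$ \emph{blockers} & $0$ & $T$ & $g^{-K-1}$\\
\emph{stream} $\ell$, for $1\le\ell\le K$ & one job at each integer in $[\tau_\ell,\tau_\ell+L_\ell)$ & $1$ & $g^{-\ell-1}$\\
\emph{final stream} & $m$ jobs at each multiple of $1/g$ & $1/g$ & $g^{-K-2}$\\
 & in $[T,T+L_{K+1})$ & & \\
\hline
\end{tabular}
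\end{center}
The jobs outside the final stream are the \emph{core} jobs. They have integer sizes, integer release times smaller than $T$, and weights at least $g^{-K-1}$. The items have total size $2T_0$, and $T=3T_0+\sum_{\ell\le K}L_\ell$. Hence the core jobs have total size exactly $mT$.

\subsection{Analysis}

Theorem~\ref{thm:lower} rests on the following lemma.

\begin{lem}\label{lem:gap}
The instance has $O(M^2g^{K+10})$ jobs, and:
\begin{enumerate}
\item If the selection instance has a solution, some schedule costs at most $\eta T_0/g$.
\item In every schedule of cost less than $T_0$, the items on the machine of the filler form one bundle $(i,z_i)$ from each row, and $z_1,\dots,z_\nu$ is a solution.
\end{enumerate}
\end{lem}

We begin with two properties of the numbers, which are proved in Appendix~\ref{app:lower}.

\begin{prop}\label{prop:numbers}
The following hold.
\begin{enumerate}
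\item A set of items from one row whose codes sum to $\sigma$ is a bundle.
\item Choose one bundle $(i,z_i)$ from each row, and let $Y_\ell$ be the total size of the chosen items of level at most $\ell$, where $\ell\le K$. If $\sum_i a^{i,z_i}_\ell\le b_\ell$, then $Y_\ell\le c_\ell$. Otherwise, $Y_\ell\ge c_\ell+g$.
\end{enumerate}
\end{prop}

The next observation describes a volume that no bar below $x$ can cover.

\begin{obs}\label{obs:stream}
Suppose that a set of jobs pending at $t$ has volume at least $gp$, where $p>0$. Suppose also that each of them either has weight at least $x$, or has size $p$ and weight $x/g$. Then $W(t)\ge x$.
\end{obs}

Indeed, the set contains a job of the first kind or at least $g$ jobs of the second kind.

\begin{defn}[punctual assignment]
An assignment is \emph{punctual} if every machine can complete its core jobs by time $T$.
\end{defn}

\begin{prop}\label{prop:punctual}
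Every schedule of cost less than $T_0$ has a punctual assignment.
\end{prop}

\begin{proof}
Suppose that some machine cannot complete its core jobs by $T$. Processing them without idling leaves the least possible volume at $T$, and this volume is a positive integer. So the given schedule has core volume at least $1$ at time $T$.

By any time $t\in[T,T+L_{K+1})$, the final stream has released volume at least $m(t-T)$. This is as much as all machines can process in $[T,t]$, so the pending volume at $t$ is still at least $1$. Observation~\ref{obs:stream} with $p=1/g$ gives $W(t)\ge g^{-K-1}$. The cost is therefore at least $L_{K+1}g^{-K-1}=T_0$.
\end{proof}

\begin{prop}\label{prop:rows}
In a punctual assignment, the machine of the filler receives streams $1,\dots,K$, and its items form exactly one bundle from each row.
\end{prop}

\begin{proof}
Consider a schedule of the core jobs that follows the assignment and ends by $T$. Their total size is $mT$, so every machine is busy throughout $[0,T)$. Each blocker is alone on its machine, which leaves two machines. Call the one with the plug the \emph{control} machine, and the other the \emph{storage} machine.

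The plug occupies all of $[T_0,T)$, so the other jobs of the control machine exactly fill $[0,T_0)$. The filler is too large to be among them, and the streams are released too late. These jobs are therefore on the storage machine.

Let $\sigma+e_i$ be the sum of the codes of the items of row $i$ on the control machine. Then $e_i$ is an integer with $|e_i|\le\sigma$. Write
\[
E_i:=\sum_{h\le i}e_h,\qquad D_i:=\sum_{h\le i}h\,e_h,
\]
and note that $|D_i|\le\nu^2\sigma<\Gamma$. Before time $t_{i+1}$, the control machine can only work on rows $1,\dots,i$. Since it is never idle, $\sum_{h\le i}(\Gamma+h)(\sigma+e_h)\ge t_{i+1}$, with equality for $i=\nu$. Equivalently,
\[
\Gamma E_i+D_i\ge0\quad(1\le i\le\nu),\qquad \Gamma E_\nu+D_\nu=0.
\]
As $E_i$ is an integer and $|D_i|<\Gamma$, we get $E_i\ge0$ for all $i$, and $E_\nu=D_\nu=0$. Summation by parts gives
\[
0=D_\nu=\nu E_\nu-\sum_{i<\nu}E_i=-\sum_{i<\nu}E_i.
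\]
Thus every $E_i$ is $0$, and so is every $e_i$. By Proposition~\ref{prop:numbers}, the control machine receives exactly one bundle from each row. The storage machine receives the other.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Using $\nu\le\Gamma\le2\nu^2\sigma g$ and $\nu(K+1)\le g$, we have
\[
T_0\le2\nu\Gamma\sigma\le4\nu^3\sigma^2g=4\nu^5(K+1)^6M^2g\le4M^2g^7.
\]
The number of jobs is $O(mT_0g^{K+2})$, which is $O(M^2g^{K+10})$ because $m\le g$.

\textbf{A solution gives a cheap schedule.}
Let $z_1,\dots,z_\nu$ be a solution. Give each blocker its own machine. One further machine processes bundle $(i,1-z_i)$ during $[t_i,t_{i+1})$ for each $i$, and then the plug.

The last machine processes the filler during $[0,2T_0)$, and each job of streams $1,\dots,K$ upon its release. This leaves exactly $T_0$ free time units in $[2T_0,T)$. The machine uses them for the items of the bundles $(i,z_i)$, which have total size $T_0$, in increasing order of level. Exactly $c_\ell$ free units precede $\tau_\ell$. By Proposition~\ref{prop:numbers}, every item of level $\ell$ is thus completed by $\tau_\ell$. All core jobs are completed by $T$, and every job of the final stream is processed upon its release.

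There are $2\nu(K+1)+m$ jobs outside the streams. Each has weight $g^{-\ell}$ for some $\ell$ and is completed by $\tau_\ell$, so by~\eqref{eq:tau} it costs at most $3T_0/g$. Each of streams $1,\dots,K$ costs $T_0/g$, and the final stream costs $mT_0/g$. The total is at most $(6\nu(K+1)+K+4m)\,T_0/g\le\eta T_0/g$.

\textbf{A cheap schedule gives a solution.}
Consider a schedule of cost less than $T_0$. By Propositions~\ref{prop:punctual} and~\ref{prop:rows}, the machine of the filler holds streams $1,\dots,K$ and one bundle $(i,z_i)$ from each row. Suppose that $\sum_i a^{i,z_i}_\ell>b_\ell$ for some $\ell$, and fix $t\in[\tau_\ell,\tau_\ell+L_\ell)$.

On this machine, consider the filler, the items of level at most $\ell$, and streams $1,\dots,\ell$. By Proposition~\ref{prop:numbers}, those released by $t$ have total size at least
\[
2T_0+(c_\ell+g)+\sum_{h=1}^{\ell-1}L_h+(t-\tau_\ell)=t+g.
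\]
So their volume at $t$ is at least $g$. All of them have weight at least $g^{-\ell}$, except for the unit jobs of stream $\ell$, which have weight $g^{-\ell-1}$. Observation~\ref{obs:stream} gives $W(t)\ge g^{-\ell}$. The cost is then at least $L_\ell g^{-\ell}=T_0$, a contradiction.
\end{proof}

It remains to produce hard selection instances. We use the standard method of packing many clauses into the digits of a few numbers (compare~\cite{PW10}). The proof is in Appendix~\ref{app:lower}.

\begin{prop}\label{prop:sat}
Consider a 3-CNF formula with $v$ variables and $c$ clauses, and let $\nu=v+2c$. For every $k\ge1$, one can construct in time polynomial in $\nu$ and $k$ a selection instance with parameters $(\nu,2k,6^{\lceil\nu/k\rceil})$ that has a solution if and only if the formula is satisfiable.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $C:=4800$ and $\gamma:=\min\{1/200,\ \delta/(16C)\}$, and suppose that the algorithm exists. Since $\rho(n)\le n^\gamma$, we have $\kappa(n)\ge1/(2\gamma)\ge100$ for large $n$.

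Take a formula for which $\nu=v+2c$ is large. Let $n\ge4$ be the least power of $2$ with $\kappa(n)\log n\ge C\nu$, and write $\kappa=\kappa(n)$. Since $\kappa\le\log n$, we have $\nu\le\log^2n$, so $n$ is large as well. The minimality of $n$ and the monotonicity of $\rho$ give
\begin{equation}\label{eq:choice}
C\nu\le\kappa\log n\le4\kappa(n/2)\log(n/2)\le4C\nu.
\end{equation}

Apply Proposition~\ref{prop:sat} with $k:=\lfloor\kappa/100\rfloor\ge\kappa/200$. Then apply the construction with $g:=\rho(n)\log^4n$. This is allowed, because $\eta=O(\log^3n)$ and hence $\eta+1<\log^4n$. We have $\log g\le4(\log n)/\kappa$ and $K+10\le12k\le0.12\,\kappa$. By~\eqref{eq:choice}, also $\nu/k\le200(\log n)/C$. Therefore
\[
g^{K+10}\le n^{0.48},\qquad M^2\le36\cdot2^{6\nu/k}\le36\,n^{1/4},
\]
and the instance has fewer than $n$ jobs.

Pad it to exactly $n$ jobs with unit jobs of weight $g^{-K-2}/n$, released at consecutive integer times after the final stream. This adds at most $T_0/g$ to the cost in the first part of Lemma~\ref{lem:gap}, and does not affect the second part. Multiplying all times by $g$ and all weights by $ng^{K+2}$ makes all input numbers integers of value $O(n^2)$. We continue to measure costs in the original scale.

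If the formula is satisfiable, the algorithm returns a schedule of cost at most $\rho(n)(\eta+1)T_0/g<T_0$. Its assignment then exhibits a solution of the selection instance. If the formula is unsatisfiable, no solution exists. So inspecting the assignment decides the formula.

Since $\gamma\kappa\ge1/2$, the total time is $O(n^2+n^{\gamma\kappa})=O(n^{4\gamma\kappa})$. By~\eqref{eq:choice} this is $O(2^{16C\gamma\nu})=O(2^{\delta\nu})$, contradicting ETH.
\end{proof}

\begin{cor}
Assume ETH, and fix $m\ge2$. On $m$ identical machines, no polynomial-time algorithm has ratio $n^{o(1)}$, and no algorithm with running time $n^{o(\log n/\log\log n)}$ has constant ratio.
\end{cor}

\begin{proof}
For the first claim, take $\rho(n)=\lceil n^{\epsilon}\rceil$ with a rational $0<\epsilon<\gamma$. Then $\gamma\kappa(n)$ tends to $\gamma/\epsilon$, which exceeds any given exponent when $\epsilon$ is small. For the second claim, take $\rho$ constant.
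\end{proof}

\section{Weighted Flow Time -- Algorithm for Unrelated Machines}\label{sec:upper}

This section proves the matching upper bound.

\begin{thm}\label{thm:upper}
For every integer $2\le R\le n$, there is an $O(R\log n)$-approximation algorithm for $m$ unrelated machines whose running time is $n^{O(m\log n/\log R)}$ times a polynomial in the input length.
\end{thm}

\subsection{The Algorithm}

Round the weights up to powers of $2$, which loses a factor of at most $2$. Let $\opt$ be the optimal cost after this rounding. We guess a power of two $Z$ with $\opt\le Z<2\opt$. A machine $i$ is \emph{allowed} for job $q$ if $w_qp_{iq}\le Z$.

\begin{defn}[bands and layers]
Let $\Lambda:=n^4$. The \emph{band} of job $q$ is $\lfloor\log_\Lambda w_q\rfloor$. For an integer $b$, \emph{layer} $b$ consists of the jobs of bands $b$ and $b+1$. Its \emph{time unit} is $u_b:=Z/(n^2\Lambda^{b+2})$.
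\end{defn}

Thus a job of band $\beta$ belongs to exactly two layers, $\beta-1$ and $\beta$.

\paragraph{Shifted Release Times.}
We define a time $r'_q$ for each job $q$, in decreasing order of bands. If $q$ has band $\beta$, then $r'_q$ is the earliest time, at or after $r_q$, that lies in no shadow of a job of band at least $\beta+5$. The \emph{shadow} of $q$ is the interval $[r'_q,\,r'_q+5n^{15}u_\beta)$. The shadows that $q$ must avoid have total length at most $5n^{16}u_{\beta+5}=5n^{-4}u_\beta$. Hence
\begin{equation}\label{eq:shift}
r_q\le r'_q\le r_q+u_\beta.
\end{equation}

\paragraph{Deadlines.}
In layer $b$, we measure time in units of $u_b$. A job $q$ of this layer has \emph{rounded release time} $\hat r_q:=\lceil r'_q/u_b\rceil$ and \emph{rounded size} $\lceil p_{iq}/u_b\rceil$ on machine $i$. Let $H:=\lceil\log_R(2n^{10})\rceil$. The \emph{candidate deadlines} of $q$ in this layer are
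\[
d_q(h):=R^h\bigl(\lfloor\hat r_q/R^h\rfloor+2\bigr),\qquad h=0,\dots,H.
\]
They satisfy
\begin{equation}\label{eq:deadline}
\hat r_q+R^h<d_q(h)\le\hat r_q+2R^h\le\hat r_q+4n^{11}.
\end{equation}

\begin{defn}[plan]
A \emph{plan} gives each job one allowed machine, and one candidate deadline in each of its two layers. It is \emph{valid} if, for each layer and each machine separately, the rounded jobs can meet their deadlines. Giving $q$ the deadline $d$ in layer $b$ has \emph{price} $w_q(u_bd-r_q)$. The price of a plan is the sum of these $2n$ prices.
\end{defn}

\paragraph{Description of the Algorithm.}
For each guess of $Z$:
\begin{enumerate}
\item Compute a valid plan of minimum price, if one exists.
\item Keep its assignment, discard its deadlines, and run the stack rule on each machine with the original sizes and release times.
\end{enumerate}
Return the cheapest schedule found.

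\subsection{Analysis}

A valid plan is not a schedule, since several layers may use the same machine at the same time. The main lemma shows that its assignment is good regardless.

\begin{lem}\label{lem:merge}
If a valid plan has price $F$, then the stack rule on its assignment has cost at most $(\log n+2)(F+2Z)$.
\end{lem}

We also need to know that a cheap plan exists and can be found. The next two propositions are proved in Appendix~\ref{app:upper}.

\begin{prop}\label{prop:exists}
If $\opt\le Z$, some valid plan has price at most $24RZ$.
\end{prop}

\begin{prop}\label{prop:dp}
A valid plan of minimum price can be found, if one exists, in time $n^{O(m(H+1))}$ times a polynomial in the input length.
\end{prop}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Rounding only increases sizes and release times. So each layer, taken alone, has a schedule of its original jobs that follows the assignment and meets the deadlines. The costs of these \emph{layer schedules} sum to at most $F$.

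Fix a machine that receives some job, and consider only its jobs. Let $W_b(t)$ be the weight pending on it in the schedule of layer $b$. Since the machine is allowed for its jobs, those of band at least $b+2$ have total size at most $s_b:=nZ/\Lambda^{b+2}$. Call $t$ \emph{$b$-quiet} if the interval $(t-s_b,t]$ contains no release time, and no completion time of the schedule of layer $b$. The times that are not $b$-quiet have measure at most $2ns_b$.

Suppose that $t$ is $b$-quiet. Let $S$ consist of the jobs pending at $t$ in the schedule of layer $b$, together with all jobs of bands below $b$. We claim that $S$ excuses $t$. The other jobs of layer $b$ that are released by $t$ are completed in that schedule by $t-s_b$. The jobs of band at least $b+2$ that are released by $t$ are already released by $t-s_b$, so they fit into $(t-s_b,t]$. This proves the claim.

Let $b_1<\dots<b_k$ be the bands that occur on this machine. The jobs of band at most $b_j$ have total weight at most $n\Lambda^{b_j+1}$. Given $t$, apply the claim to the least $j$ for which $t$ is $b_j$-quiet. If there is no such $j$, use the set of all jobs, which excuses every time. In both cases,
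\[
\Phi(t)\le\sum_{j=1}^k\Bigl(W_{b_j}(t)+n\Lambda^{b_j+1}\cdot\mathbf{1}[\,t\text{ is not $b_j$-quiet}\,]\Bigr).
\]
Each indicator term has integral at most $n\Lambda^{b_j+1}\cdot2ns_{b_j}=2Z/n$. Over all machines there are at most $n$ such terms. The integrals of $\Phi$ over all machines therefore sum to at most $F+2Z$, and Lemma~\ref{lem:bar} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Since $1\le\opt\le(\sum_qw_q)(\sum_q\min_ip_{iq})$, there are polynomially many guesses of $Z$. For the correct guess, Proposition~\ref{prop:exists} and Lemma~\ref{lem:merge} bound the cost by
\[
(\log n+2)(24R+2)Z=O(R\log n)\cdot\opt.
\]
As $R\le n$, we have $H+1=O(\log n/\log R)$, so Proposition~\ref{prop:dp} gives the running time.
\end{proof}

\section{Discussion and Open Problems}

For a fixed number of machines, and under ETH, our bounds determine the exponent of the running time for ratios from $\log^2n$ up to a fixed power of $n$. For smaller ratios we prove only the lower bound $n^{\Omega(\log n/\log\log n)}$. We do not know whether a constant ratio requires time $n^{\Omega(\log n)}$. We also do not know whether the factor $m$ in the exponent of Theorem~\ref{thm:upper} is necessary.

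The reduction needs jobs to be indivisible between machines, and it needs many different weights. It therefore says nothing about schedules with migration or about unweighted flow time. For the unweighted non-migratory problem, it would be interesting to know whether the scheme of~\cite{Ban05} can be made polynomial.

\appendix

\section{Additional proofs from Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:bar}]
In the stack of jobs of weight $w$, a bar at height $x$ \emph{covers} the lowest $\lfloor x/w\rfloor$ jobs, or all of them if there are fewer. The covered volume is thus the largest volume of any set of at most $\lfloor x/w\rfloor$ jobs in that stack.

Let $S$ excuse $t$, with $w(S)=\Phi(t)$. At time $\tau$, place the bar at the total weight of the jobs of $S$ released so far, and let $U(\tau)$ be the volume that it does not cover. Let $V(\tau)$ be the pending volume when only the jobs outside $S$ are processed, without unnecessary idling. We show that $U(\tau)\le V(\tau)$, treating simultaneous releases one at a time. Initially both are $0$.
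\begin{enumerate}
\item \textbf{A job $q\notin S$ is released.} The covered volume does not decrease, so $U$ grows by at most $p_q$. The volume $V$ grows by exactly $p_q$.
\item \textbf{A job $q\in S$ is released.} The bar rises by $w_q$, which makes room for one more job in the stack of $q$. The covered volume grows by at least $p_q$, so $U$ does not grow.
\item \textbf{Time passes.} If $U>0$, some stack is higher than the bar. Then so is the stack being processed, and its top job is uncovered. Thus $U$ decreases at rate $1$, while $V$ decreases at rate at most $1$. If $U=0$, it remains $0$ until the next release.
\end{enumerate}
Since $S$ excuses $t$, we have $V(t)=0$ and hence $U(t)=0$. So every stack has height at most $\Phi(t)$ at time $t$. In particular, no pending job has weight above $\Phi(t)$. The jobs of weight at most $\Phi(t)/n$ have total weight at most $\Phi(t)$. The remaining pending jobs lie in at most $\log n+1$ stacks, which proves the lemma.
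\end{proof}

\section{Additional proofs from Section~\ref{sec:lower}}\label{app:lower}

\begin{proof}[Proof of Proposition~\ref{prop:numbers}]
\textbf{The first claim.}
The tags of the set sum to a multiple of $\theta$. This sum has absolute value at most $K+K(K+1)<\theta$, so it is $0$. The tags with $z=1$ are multiples of $K+1$, and those with $z=0$ sum to a number in $[-K,K]$. Hence both partial sums are $0$. Within one bundle, tags sum to $0$ only for the empty set and for the whole bundle. The set is therefore a union of bundles, and since its codes sum to $\sigma$, it is a single bundle.

\textbf{The second claim.}
In bundle $(i,z_i)$, the codes of levels $1,\dots,\ell$ sum to
\[
\theta\,(\ell M+a^{i,z_i}_\ell)+\ell(K+1)^{z_i},
\]
which lies between $0$ and $\sigma$. Multiplying by $\Gamma+i$ and summing over the rows gives
\[
Y_\ell=\Gamma\theta\Bigl(\nu\ell M+\sum_i a^{i,z_i}_\ell\Bigr)+\xi,
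\qquad 0\le\xi\le\Gamma\nu K(K+1)+\nu^2\sigma.
\]
Since $\nu^2\sigma=\Gamma-g$ and $\nu K(K+1)+1\le\theta$, we have $0\le\xi\le\Gamma\theta-g$. Both assertions now follow from the definition of $c_\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sat}]
Remove repeated literals within a clause, and add two fresh variables to each clause. There are now $\nu$ variables. The original formula is satisfiable if and only if some assignment makes exactly three literals true in every extended clause.

Divide the clauses into $k$ groups of at most $\lceil\nu/k\rceil$ clauses, and number the clauses of each group from $0$. Let $M=6^{\lceil\nu/k\rceil}$. For group $j$, let $\alpha^{i,z}_j$ be the sum of $6^h$ over the clauses $h$ of the group in which setting variable $i$ to $z$ makes a literal true. Let $\beta_j$ be the sum of $3\cdot6^h$ over all clauses $h$ of the group. Both numbers are less than $M$.

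A clause has at most five literals, so the sum $\sum_i\alpha^{i,z_i}_j$ has no carries in base $6$. It equals $\beta_j$ exactly when every clause of the group has three true literals. We express this equation by the two inequalities
\[
\sum_i\alpha^{i,z_i}_j\le\beta_j,\qquad \sum_i\bigl(M-1-\alpha^{i,z_i}_j\bigr)\le\nu(M-1)-\beta_j.
\]
These $2k$ inequalities form the required selection instance.
\end{proof}

\section{Additional proofs from Section~\ref{sec:upper}}\label{app:upper}

\begin{proof}[Proof of Proposition~\ref{prop:exists}]
Take an optimal schedule, and let $F^*_q$ be the flow time of $q$ in it. Since $w_qF^*_q\le Z$, it uses only allowed machines. We keep its assignment.

Fix a layer $b$ and a machine, and restrict the schedule to the corresponding jobs. By~\eqref{eq:shift}, shifting and rounding delay each release by at most two units $u_b$. Delay the whole schedule by two units. Then, at each completion, insert the extra processing required by the rounded size, and postpone everything that follows. Each insertion is shorter than one unit.

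This is a schedule of the rounded jobs. In it, the time $f_q$ from $\hat r_q$ to the completion of $q$, measured in units of $u_b$, satisfies
\[
1\le f_q\le F^*_q/u_b+2n\le2n^{10}.
\]
The last step uses $F^*_q\le Z/\Lambda^b=n^{10}u_b$. Give $q$ the deadline $d_q(h)$ for the least $h\ge0$ with $R^h\ge f_q$. Then $h\le H$ and $R^h\le Rf_q$, and by~\eqref{eq:deadline} the deadline is met. Since $w_qu_b\le Z/n^2$, its price is at most
\[
w_qu_b\,(2R^h+2)\le4R\,w_qu_bf_q\le4R\,(w_qF^*_q+2Z/n).
\]
Summing over all jobs and both of their layers gives at most $8R(\opt+2Z)\le24RZ$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dp}]
Read the jobs in non-decreasing order of $r'_q$. Within each layer, this order agrees with the rounded release times.

\textbf{One register per layer.}
The register of a layer describes its EDF schedules at the rounded release time $t$ of the last job read from that layer. For each machine and each deadline greater than $t$, it stores the remaining volume with that deadline. Such a deadline equals $R^h(\lfloor t/R^h\rfloor+1)$ or $R^h(\lfloor t/R^h\rfloor+2)$ for some $h\le H$. So a register has at most $2m(H+1)$ entries, all initially zero.

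To read a job $q$, we choose its machine and its two deadlines, and pay their prices. In each of its two layers, we advance EDF to time $\hat r_q$ and add $q$. We \emph{reject} if, on some machine, the volume due by some deadline $d>\hat r_q$ exceeds $d-\hat r_q$.

If no rejection occurs, EDF meets every deadline. Conversely, EDF meets every deadline of a valid plan, so such a plan is not rejected. The accepted sequences of choices are therefore exactly the valid plans. By~\eqref{eq:deadline}, the entries of an accepted register are integers between $0$ and $4n^{11}$. Thus a register has $N=n^{O(m(H+1))}$ possible contents.

\textbf{A light job clears the heavy registers.}
By~\eqref{eq:deadline}, both deadlines of a job $q'$ of band $\beta'$ occur by time $r'_{q'}+5n^{11}u_{\beta'-1}$. This is the end of its shadow. Suppose that we read a job $q$ of band $\beta$. By the choice of $r'_q$, the shadow of every earlier job of band at least $\beta+5$ has ended by $r'_q$.

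Consequently, in every layer $b\ge\beta+5$, EDF would empty the register before the next job of that layer is added. We may therefore set all these registers to zero when reading $q$, without affecting any later step. With this convention, a job of band $\beta$ uses registers $\beta-1$ and $\beta$, clears those from $\beta+5$ upwards, and touches no others.

\textbf{The recursion.}
Split the sequence of jobs at a job of minimum band, and recursively split the parts to its left and right. This produces $n$ nonempty \emph{segments}. If $\beta$ is the minimum band in a segment, its \emph{window} is the set of six registers $\beta-1,\dots,\beta+4$. The segment does not touch any register below its window.

For contents $s$ and $s'$ of the window, let $A[s,s']$ be the minimum price of accepted choices for the segment that take the window from $s$ to $s'$. Here the registers above the window start at zero and may end with any contents. The desired price is the least entry for the whole sequence in which $s$ is zero.

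To compute $A[s,s']$, let $q$ be the splitting job. Enumerate the contents $s_1$ of the window just before $q$, and the choices for $q$. These determine the contents $s_2$ just after $q$. The left part must take $s$ to $s_1$, and the right part must take $s_2$ to $s'$. Both parts start with zeros above the window, the right part because $q$ clears those registers.

An empty part leaves the window unchanged at no price. A nonempty part has minimum band $\beta'\ge\beta$, so its best price can be read from its own table, as follows. The registers of our window below $\beta'-1$ must be unchanged. The registers common to both windows have prescribed initial and final contents. The registers of its window above $\beta+4$ start at zero, and we minimize over their final contents.

Each table is thus computed with $N^{O(1)}$ operations on numbers of polynomial length. Recording the minimizing choices recovers the plan.
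\end{proof}

\end{document}
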